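\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}

\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\err}{err}

\title{A Locally $\ell_1$ Metric Space Can Be Polylogarithmically Far from $\ell_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n\ge k$, we construct an $n$-point metric space whose $k$-point subsets all embed isometrically into $\ell_1$, while the whole space requires distortion $(\log (n/k))^{\Omega(1)}$. The known upper bound is $O(\log(n/k))$, so this answers the $\ell_1$ case of a question of Arora, Lov\'asz, Newman, Rabani, Rabinovich, and Vempala up to the value of the exponent. For $k=\sqrt n$, the previously published lower bound was a constant. The same construction gives an integrality gap of $(\log(n/k))^{\Omega(1)}$ for the degree-$k$ sum-of-squares relaxations of Sparsest Cut with general demands and of Min UnCut. We close with some open problems.
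\end{abstract}

\section{Introduction}
This paper concerns the case $p=1$ of the following question of Arora, Lov\'asz, Newman, Rabani, Rabinovich, and Vempala~\cite{ALNRRV}. Makarychev and Makarychev~\cite{MM} restate it as open in their paper on unions of Euclidean metric spaces.

\begin{question}\label{q:main}
Suppose that all $k$-point subsets of an $n$-point metric space $X$ are isometric to subsets of $\ell_p$. How large can the $\ell_p$ distortion of $X$ be? Denote the supremum by $D_{n,k,p}$.
\end{question}
\noindent We prove that $D_{n,k,1}$ grows at least as a fixed power of $\log(n/k)$.

\medskip
The case $p=1$ comes from the study of lift-and-project relaxations. A solution of the Sherali--Adams or sum-of-squares relaxation of a cut problem defines a metric whose small subsets lie in $\ell_1$, and a low-distortion embedding of this metric into $\ell_1$ rounds the solution. Charikar, Makarychev, and Makarychev~\cite{CMM} proved that
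\begin{equation}\label{eq:CMM}
\Omega\Bigl(\frac{\log n}{\log k+\log\log n}\Bigr)\le D_{n,k,1}\le O\bigl(\log (2n/k)\bigr).
\end{equation}
For $k=n^\varepsilon$ the left side is a constant. If it were the truth, then Sparsest Cut would have a constant-factor approximation in time $\exp(n^{\varepsilon})$ for every $\varepsilon>0$, in analogy with the subexponential algorithm for Unique Games~\cite{ABS}. Manurangsi and Trevisan~\cite{MT} used sum-of-squares to obtain an $O(r)$-approximation for Min UnCut and Uniform Sparsest Cut in time $\exp(n/2^{r^2})n^{O(1)}$, and they list subexponential constant-factor approximation as open.

The published integrality gaps leave this range of parameters undecided. The Sherali--Adams gaps of~\cite{CMM-SA,GTW} are constants at $n^\varepsilon$ rounds. The gaps for Sherali--Adams with a semidefinite constraint~\cite{KS,RS,KaneMeka} require $n^{o(1)}$ rounds. The gap for a linear number of Lasserre rounds in~\cite{GSZ} is a fixed constant. Ebrahimnejad and Oveis Gharan~\cite{EO} used high-dimensional expanders to refute a conjecture of Steurer that would have given a subexponential algorithm, which rules out one approach to rounding. Two recent preprints~\cite{OAI1,OAI2} show that Min UnCut and Uniform Sparsest Cut are NP-hard to approximate within any constant. Those statements allow a polynomial blow-up whose degree depends on the constant, so they do not address a fixed exponent such as $k=\sqrt n$.

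\begin{figure}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
 & lower bound~\cite{CMM} & Theorem~\ref{thm:main} & upper bound~\cite{CMM}\\ \hline
$k=\sqrt n$ or $k=n^{0.99}$ & $\Omega(1)$ & $(\log n)^{\Omega(1)}$ & $O(\log n)$\\ \hline
$k=\alpha n$ & $\Omega(1)$ & $(\log (1/\alpha))^{\Omega(1)}$ & $O(\log (2/\alpha))$\\ \hline
\end{tabular}
\caption{Bounds on $D_{n,k,1}$ for large $k$.}
\end{figure}

\subsection{Preliminaries}
Logarithms are natural, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. For a tuple $\sigma=(v_1,\dots,v_K)$ and $J\subset[K]$, we write $\sigma_{-J}=(v_j)_{j\notin J}$. The characters of $\{0,1\}^b$ are $\chi_a(s)=(-1)^{\langle a,s\rangle}$. We use the standard fact that a finite pseudometric lies in $\ell_1$ if and only if it is a nonnegative combination of cut pseudometrics.

A \emph{pseudoexpectation of degree $k$} is a linear functional $\tilde\E$ on the span of the functions of at most $k$ variables, with $\tilde\E1=1$ and $\tilde\E P^2\ge0$ whenever $P$ is a sum of functions of at most $k/2$ variables each. On any $k/2$ variables it is the expectation with respect to a probability distribution. The degree-$k$ sum-of-squares relaxation of a cut problem optimizes over pseudoexpectations in variables $f(x)\in\{\pm1\}$.

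Our geometric input is the following theorem. It combines the Ramanujan graphs of~\cite{LPS} with their action on a product of trees; see~\cite{JL}.

\begin{theorem}[\cite{LPS,JL}]\label{thm:LPS}
Let $p_1,\dots,p_R\equiv1\pmod 4$ be distinct primes, and let $q\equiv 1\pmod{4p_1\cdots p_R}$ be a prime. Let $\mathcal T$ be the Cartesian product of the $(p_i+1)$-regular trees, $i\in[R]$. There is a group of automorphisms of $\mathcal T$, preserving the $R$ directions, such that $\mathcal T$ covers the quotient $G$, and $G$ is a simple graph on $q(q^2-1)/2$ vertices. The edges of $G$ in direction $i$ form a graph whose second largest eigenvalue is at most $2\sqrt{p_i}$.
\end{theorem}

\subsection{Our Results}
\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all $n\ge k\ge1$,
$$D_{n,k,1}\ge c\,(\log (n/k))^{c}.$$
\end{theorem}

Together with~\eqref{eq:CMM}, this gives $D_{n,k,1}=(\log(n/k))^{\Theta(1)}$ as $n/k\to\infty$. In particular, $D_{n,k,1}$ stays bounded if and only if $n/k$ does. The metric that we construct comes from a pseudoexpectation, which gives our second result.

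\begin{theorem}\label{thm:sos}
There are absolute constants $c,C>0$ such that, whenever $n\ge Ck$, there are weighted $n$-vertex instances of Sparsest Cut with general demands and of Min UnCut on which the degree-$k$ sum-of-squares relaxation has integrality gap at least $c\,(\log(n/k))^{c}$.
\end{theorem}

Thus degree $n^{0.99}$ still leaves a polylogarithmic gap. For Min UnCut, the whole tradeoff of~\cite{MT} between degree and approximation ratio is optimal up to a fixed power of the ratio. Our exponent $c$ is very small, and we do not determine its best value.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}
Here is the plan. We take a constraint system that is satisfiable on every small set of variables. We sample a few of its variables and distribute them among $K$ parties. Then we form a graph whose vertices are real-valued functions of the parties' labels. A local solution $t$ gives a cheap cut $h\mapsto\sign h(t)$ of the corresponding part of the graph, and these cuts define our metric. Proposition~\ref{prop:decode} shows that a cheap cut of the \emph{whole} graph yields short lists of labels, and that most of these lists survive the removal of any few parties. Lemma~\ref{lem:design} turns them into lists for individual variables. Finally, Lemma~\ref{lem:nolists} shows that our constraint system has no such lists.

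Throughout, $K$ is larger than an absolute constant, and
$$g=K^{1/10000},\qquad S=K^2.$$

\begin{definition}
A \emph{symmetric graph} is a finite set $V$ with a fixed-point-free involution $x\mapsto -x$, edge weights $c(x,y)=c(-x,-y)\ge0$, and a probability measure $\pi$ with $\pi(x)=\pi(-x)$. A \emph{labeling} is an odd function $f:V\to\{-1,0,1\}$. Its cost is
$$\cost(f)=\sum_{\{x,y\}}c(x,y)\,|f(x)-f(y)|.$$
A labeling is \emph{cheap} if $\cost(f)\le g$ and $\int|f|\,d\pi\ge3/4$.
\end{definition}

\begin{proposition}\label{prop:decode}
Let $\sigma=(v_1,\dots,v_K)$ be a random tuple with finite support $\mathcal S$. For each $\sigma\in\mathcal S$, let $\Omega_\sigma\subset(\{0,1\}^b)^K$ be nonempty. There is a symmetric graph on at most $|\mathcal S|\exp((Kb)^{O(1)})$ vertices with the following properties.
\begin{enumerate}
\item Each vertex is a pair $(\sigma,h)$ with $h:\Omega_\sigma\to\mathbb R\setminus\{0\}$, or a pair $(\sigma_{-J},h)$ with $h:(\{0,1\}^b)^{[K]\setminus J}\to\mathbb R\setminus\{0\}$. The involution negates $h$. The weights are $c=\E_\sigma c_\sigma$, where $c_\sigma$ involves only $\sigma$ and its subtuples. For every $t\in\Omega_\sigma$, the labeling $\sign h(t)$ has cost at most $1$ with respect to $c_\sigma$.
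\item If there is a cheap labeling, then there are lists $L_j(\sigma_{-J})\subset\{0,1\}^b$ of size at most $K^2$, for $j\in[K]$ and $|J|\le24$, for which the following holds with probability at least $K^{-1/300}$. There are $t\in\Omega_\sigma$, a set $H\subset[K]$ with $|H|\ge K^{1-1/300}$, and sets $T_1,\dots,T_K\subset[K]$ of size at most $K^{0.6}$, such that
$$t_j\in L_j(\sigma_{-J})\qquad\text{whenever } |J|\le 24\text{ and } j\in H\setminus T(J),$$
where $T(J)=\bigcup_{i\in J}T_i$.
\end{enumerate}
\end{proposition}

We prove the proposition in Section~\ref{sec:decode}. One may think of $T_i$ as the set of parties whose labels are lost when party $i$ is removed.

\subsection{The constraint system}
Let $R=S^{13}$. Choose distinct primes $p_1,\dots,p_R\equiv1\pmod4$ in $[S^{16},2S^{16}]$, and let $G=(U,E)$ be a graph from Theorem~\ref{thm:LPS}. Put
$$N=|U|,\qquad \Delta=\sum_i(p_i+1),\qquad \lambda=S^{-7},\qquad r=\lceil8\lambda\Delta\rceil,\qquad m=4^\Delta.$$
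The graph $G$ is $\Delta$-regular, and its second eigenvalue is at most $\lambda\Delta$. Hence
\begin{equation}\label{eq:sparse}
\text{every set $A$ of at most $\lambda N$ vertices spans at most $\lambda\Delta|A|$ edges.}
\end{equation}

Let $E(u)$ be the set of edges at $u$, and let $\Sigma$ be a set of $m^{C_1r}$ labels, where $C_1$ is a large absolute constant. For each $u\in U$ and $\alpha\in\Sigma$ we will choose a word $y_u(\alpha)\in[m]^{E(u)}$. Labels $\alpha$ at $u$ and $\alpha'$ at $u'$ \emph{match} on the edge $e=uu'$ if $y_u(\alpha)_e=y_{u'}(\alpha')_e$. A \emph{local solution} on $W\subset U$ is a map $W\to\Sigma$ whose values match on every edge inside $W$.

\begin{lemma}\label{lem:csp}
The words can be chosen so that the following hold.
\begin{enumerate}
\item For each $u$ there is a distribution $\nu_u$ on $\Sigma$ under which any $r$ symbols of $y_u$ are independent and uniform.
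\item There are distributions $\mu_W$ on local solutions, for all $|W|\le\lambda N/2$, that are consistent under restriction.
\item For any lists $\Lambda(u)\subset\Sigma$ of size at most $2^\Delta$, there are sets $\Out(u,\alpha)\subset E(u)$ of size $O(r)$ with this property: if $\alpha\in\Lambda(u)$ and $\alpha'\in\Lambda(u')$ match on $e=uu'$, then $e\in\Out(u,\alpha)\cup\Out(u',\alpha')$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. We argue as in~\cite{AH}. Choose the words at $u$ independently and uniformly. If $\nu_u$ does not exist, then by separation some function $\varphi$ on $[m]^{E(u)}$ has mean zero, is a sum of functions of $r$ coordinates each, and is positive on all the chosen words. Such sums form a space of dimension at most $(\Delta m)^r\le m^{2r}$. By hypercontractivity, each nonzero one with mean zero is negative with probability at least $m^{-O(r)}$ \cite[Chapter~10]{OD}. By the $\varepsilon$-net theorem~\cite{HW}, with probability at least $1/2$ a sample of $m^{C_1r}$ words meets every set $\{\varphi<0\}$. We choose the words conditioned on the existence of $\nu_u$, independently for different $u$.

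2. This is the closure argument of~\cite{BGMT}. For $|A|\le\lambda N$, let $\mu'_A$ be $\prod_{u\in A}\nu_u$ restricted to local solutions and normalized. Call $A$ \emph{closed} if each vertex outside $A$ has at most $4\lambda\Delta$ neighbors in $A$.

Suppose that $A$ is closed, $A\subsetneq A'$, and $|A'|\le\lambda N$. By~\eqref{eq:sparse}, some vertex of $A'\setminus A$ has at most $2\lambda\Delta$ neighbors in $A'\setminus A$, and so at most $r$ neighbors in $A'$. By item~1, summing over its label multiplies the weight of every assignment to the other vertices by the same positive constant. Repeating this, we see that $\mu'_{A'}$ is well defined (take $A=\varnothing$) and has marginal $\mu'_A$.

Starting from $W$, add vertices with more than $4\lambda\Delta$ neighbors in the current set as long as possible. By~\eqref{eq:sparse}, at most $|W|/3$ vertices are added. The result $\overline W$ is the smallest closed set containing $W$, so it is monotone in $W$. Let $\mu_W$ be the marginal of $\mu'_{\overline W}$.

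3. Put $r'=4(C_1r+3)$. Consider a nonempty set $\mathcal L$ of pairs $(u,\alpha)$, with at most $2^\Delta=\sqrt m$ pairs for each $u$. Call it \emph{dense} if each element is matched, on more than $r'$ different edges, by elements of $\mathcal L$. We show that with positive probability there is no dense set.

By~\eqref{eq:sparse}, a dense set occupies more than $\lambda N$ vertices. So its size $l$ exceeds $\lambda N$, and there are at most $(e|\Sigma|/\lambda)^l$ candidates of size $l$. Fix a candidate and an order of $U$. If the candidate is dense, then in this order or in its reverse, at least $r'l/2$ of its $\Delta l$ symbols equal a symbol of the candidate at an earlier vertex. For unconditioned words, this has probability at most $2\cdot2^{\Delta l}m^{-r'l/4}$. The conditioning in item~1 costs a factor of at most $2^l$. So the probability that a dense set exists is at most $\sum_{l\ge1}m^{(C_1r+2-r'/4)l}=\sum_{l\ge 1}m^{-l}<1$.

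Now start with all pairs $(u,\alpha)$ with $\alpha\in\Lambda(u)$. Repeatedly delete a pair that is matched by remaining pairs on at most $r'$ edges, and let $\Out(u,\alpha)$ be the set of these edges.
\end{proof}

\subsection{Sampling variables}
An \emph{oriented cube} in $\mathcal T$ is a product of $R$ oriented edges, one from each tree. Choose an oriented cube uniformly, modulo the covering group. Choose distinct \emph{special directions} $i_1,\dots,i_S\in[R]$ uniformly at random. Give every other direction $i$ an independent uniform \emph{threshold} $\tau_i\in\{0,\dots,S\}$. For $s\in[S]$, consider the corner obtained from the initial corner by flipping the directions
$$\{i:\tau_i<s\}\cup\{i_1,\dots,i_{s-1}\}.$$
Let $x_{2s-1}\in U$ be its image in $G$, and let $x_{2s}$ be the image of the corner obtained by flipping $i_s$ as well. Thus $x_{2s-1}x_{2s}$ is an edge of $G$. The tuple $x=(x_1,\dots,x_{2S})$ takes at most $N\exp(K^{O(1)})$ values.

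Reversing a fixed set of directions is a bijection on oriented cubes. So we may view the cube from any $x_a$: this vertex is uniform in $U$, the cube is given by one independent uniform edge at $x_a$ in each direction, and all of this is independent of the special directions and thresholds.

For $a',a''\in[2S]$, possibly equal, let $x_{-a',a''}$ denote $x$ without these coordinates.

\begin{lemma}\label{lem:nolists}
Fix $s\in[S]$. For $a\in\{2s-1,2s\}$ and $a',a''\neq a$, let $M_a(x_{-a',a''})\subset\Sigma$ be lists of size at most $12S$. Let $\mathcal G$ be the event that some local solution $t$ on $\{x_1,\dots,x_{2S}\}$ satisfies $t(x_a)\in M_a(x_{-a',a''})$ for all these $a,a',a''$. Then $\Pr[\mathcal G]<1/S$.
\end{lemma}
\begin{proof}
For each $x\in\mathcal G$ fix such a solution $t$. Let $Y_a=t(x_a)$ on $\mathcal G$, and $Y_a=\bot$ otherwise.

\begin{claim}\label{cl:entropy}
For $a\in\{2s-1,2s\}$, the conditional entropy $H(Y_a\mid x_a)$ is at most $S^4$.
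\end{claim}
\begin{proof}
Write $Y=Y_a$. Condition on $x_a$, on the special directions, and on the cube's edges at $x_a$ in the special directions. The last two items have entropy $O(S\log S)$.

For each other direction $i$, let $X_i=\circ$ if $\tau_i\in\{0,S\}$. Otherwise let $X_i=(\tau_i,e_i)$, where $e_i$ is the cube's edge at $x_a$ in direction $i$. The variables $X_i$ are independent, and $X=(X_i)_i$ determines $x$. It is convenient to read $(0,e)$ and $(S,e)$ as $\circ$.

For $s'\in[S]\setminus\{s\}$, obtain $X_i^{s'}$ from $X_i$ by identifying $(s'-1,e)$ with $(s',e)$ for every $e$. These two states differ only in the position of the pair $x_{2s'-1},x_{2s'}$. So $X^{s'}=(X_i^{s'})_i$ determines $x_{-(2s'-1),2s'}$, and
\begin{equation}\label{eq:local}
H(Y\mid X^{s'})\le\log(12S+1).
\end{equation}

The state space of $X_i$ is a union of paths that start at $\circ$. A state $(\tau,e)$ reaches $\circ$ by lowering $\tau$ if $\tau<s$, and by raising $\tau$ otherwise. Each step is one of the identifications above. The states along a path, other than $\circ$, are equally likely, and $\Pr[X_i=\circ]=2/(S+1)$. The Cauchy--Schwarz inequality along these paths gives, for every function $\varphi$ of $X_i$,
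$$\Var\varphi\le\E(\varphi-\varphi(\circ))^2\le2S^2\sum_{s'\ne s}\E\Var(\varphi\mid X_i^{s'}).$$
On a finite probability space with smallest atom $\pi_*$, every $\varphi\ge0$ satisfies
$$\Var\varphi\le\Ent(\varphi^2)\le(2+\log(1/\pi_*))\Var\varphi;$$
see~\cite{LO} and~\cite{DS}. Here $\pi_*\ge S^{-O(1)}$. Apply these inequalities to $\varphi^2=\Pr[Z=z\mid X_i]$ and sum over $z$. For every finitely valued random variable $Z$ we obtain
$$I(Z;X_i)\le A\sum_{s'\neq s}\bigl(I(Z;X_i)-I(Z;X_i^{s'})\bigr),\qquad A=O(S^2\log S).$$

This inequality tensorizes in the usual way. Take $Z=(Y,X_{<i})$. By independence and the chain rule,
$$\sum_iI(Y,X_{<i};X_i)=I(Y;X),\qquad \sum_iI(Y,X_{<i};X_i^{s'})\ge\sum_iI(Y,X^{s'}_{<i};X_i^{s'})= I(Y;X^{s'}).$$
Since $Y$ is a function of $X$, we get $H(Y)\le A\sum_{s'}H(Y\mid X^{s'})$. By~\eqref{eq:local}, this is $O(S^3\log^2S)$. Adding the entropy of the conditioning proves the claim.
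\end{proof}

Let $\Lambda(u)$ consist of the labels $\alpha$ such that $\Pr[Y_a=\alpha\mid x_a=u]\ge e^{-S^6}$ for at least one $a\in\{2s-1,2s\}$. Then $|\Lambda(u)|\le2e^{S^6}\le2^\Delta$. By Claim~\ref{cl:entropy} and Markov's inequality,
$$\Pr[\mathcal G\text{ and }Y_a\notin\Lambda(x_a)]\le S^{-2}.$$
Take the sets $\Out$ from Lemma~\ref{lem:csp}, and let $e=x_{2s-1}x_{2s}$. If $\mathcal G$ holds and both labels lie in their lists, then $e\in\Out(x_a,Y_a)$ for one of the two values of $a$. We show that this is unlikely for $a=2s-1$.

Fix $x_a$ and $\alpha\in\Lambda(x_a)$. The cube has $R$ independent edges at $x_a$. The expected number of them in $\Out(x_a,\alpha)$ is $O(r/S^{16})=O(\lambda R)=O(S^6)$. By the Chernoff bound, this number exceeds $S^7$ with probability at most $2^{-S^7}$. Also, the set $P=\{i:\tau_i=s\}\cup\{i_s\}$ has size at least $R/(2S)$, except with probability $e^{-\Omega(S^{12})}$. So, except with probability $S^{-4}$, we have $|P|\ge S^{12}/2$, and for \emph{every} $\alpha\in\Lambda(x_a)$ at most $S^7$ of the cube's edges at $x_a$ lie in $\Out(x_a,\alpha)$.

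Now condition on $x_a$, the cube's edges at $x_a$, the set $P$, and the roles of all directions outside $P$. This determines every coordinate of $x$ except $x_{2s}$. So it determines a list of at most $12S$ labels that contains $Y_a$ on $\mathcal G$. The direction $i_s$ of $e$ is still uniform in $P$. Therefore
$$\Pr[\mathcal G,\ Y_a\in\Lambda(x_a),\ e\in\Out(x_a,Y_a)]\le S^{-4}+12S\cdot\frac{S^7}{S^{12}/2}=25S^{-4}.$$
For $a=2s$ the argument is the same, with $P=\{i:\tau_i=s-1\}\cup\{i_s\}$. Hence $\Pr[\mathcal G]\le2S^{-2}+50S^{-4}<1/S$.
\end{proof}

\subsection{Distributing the variables}
We give $x_a$ to a set $Q_a$ of parties. These sets must be in sufficiently general position that the loss of two variables rarely destroys the labels of all parties that hold a third.

\begin{lemma}\label{lem:design}
There are nonempty sets $Q_1,\dots,Q_{2S}\subset[K]$ of size at most $12$ with the following properties.
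\begin{enumerate}
\item If $|H|\ge K^{1-1/300}$, then $Q_{2s-1}\cup Q_{2s}\subset H$ for at least $K^{1.92}/2$ values of $s$.
\item If $T_1,\dots,T_K\subset[K]$ have size at most $K^{0.6}$, then at most $5K^{1.8}$ indices $a$ are \emph{bad}, meaning that $Q_a\subset T(Q_{a'}\cup Q_{a''})$ for some $a',a''\ne a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Form each $Q_a$ from $12$ independent uniform samples. For a fixed $H$, the expected number of values $s$ in item~1 is at least $K^{2-24/300}=K^{1.92}$. The Chernoff bound and a union bound over the $2^K$ sets $H$ show that item~1 holds with high probability.

For item~2, fix $T_1,\dots,T_K$. There are $\exp(O(K^{1.6}\log K))$ choices. Suppose that more than $5K^{1.8}$ indices are bad, and join each to its two witnesses $a',a''$. Any $l$ bad indices span at most $2l$ edges, so the graph on bad indices is $5$-colorable. Hence there is a set $A$ of $l=\lceil K^{1.8}\rceil$ bad indices whose witnesses lie outside $A$.

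Fix $A$ and the sets $Q_{a'}$ with $a'\notin A$. The indices in $A$ then have such witnesses independently, each with probability at most $4K^4(24K^{-0.4})^{12}=O(K^{-0.8})$. There are at most $(2eK^{0.2})^l$ choices of $A$. So the failure probability for the fixed sets $T_i$ is $O(K^{-0.6})^l$, and the union bound applies.
\end{proof}

Let $v_j=(x_a)_{a:\,j\in Q_a}$ and $\sigma=(v_1,\dots,v_K)$. Encode an assignment of labels to the coordinates of $v_j$ by $b=2S\lceil\log_2|\Sigma|\rceil=K^{O(1)}$ bits. Let $\Omega_\sigma$ be the set of encodings of local solutions on $\{x_1,\dots,x_{2S}\}$. It is nonempty by Lemma~\ref{lem:csp}. Let $V$ be the symmetric graph of Proposition~\ref{prop:decode}. Then $|V|\le N\exp(K^{O(1)})$.

\begin{lemma}\label{lem:nocheap}
The graph $V$ has no cheap labeling.
\end{lemma}
\begin{proof}
Suppose that it has one, and take the lists $L_j$ from Proposition~\ref{prop:decode}. For $J=Q_{a'}\cup Q_{a''}$, the tuple $\sigma_{-J}$ is a function of $x_{-a',a''}$. Let $M_a(x_{-a',a''})$ consist of the labels assigned to $x_a$ by members of $L_j(\sigma_{-J})$, $j\in Q_a$. It has size at most $12S$.

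With probability at least $K^{-1/300}$ we have $t$, $H$ and $T_i$ as in the proposition. By Lemma~\ref{lem:design}, there are then at least $K^{1.9}$ values of $s$ such that both $a\in\{2s-1,2s\}$ satisfy $Q_a\subset H$ and are not bad. For such an $a$ and any $a',a''\ne a$, some $j\in Q_a$ lies in $H\setminus T(Q_{a'}\cup Q_{a''})$. So $t(x_a)\in M_a(x_{-a',a''})$. By averaging, there is an $s$ for which the event of Lemma~\ref{lem:nolists} has probability at least $K^{-0.1-1/300}>1/S$. This is a contradiction.
\end{proof}

\subsection{The metric}
For $A,Z\subset V$, let $c(\partial A)$ be the weight of the edges leaving $A$. Let $Z_A$ be the set of $x\in Z$ such that $A$ separates $x$ from $-x$.

\begin{lemma}\label{lem:demands}
There is a set $Z=-Z\subset V$ with $\pi(Z)\ge1/4$ such that $c(\partial A)\ge\frac g4\,\pi(Z_A)$ for all $A\subset V$.
\end{lemma}
\begin{proof}
Suppose not. Start with $Z=V$. While $\pi(Z)\ge1/4$, choose a set $A$ violating the inequality. Put $f=1$ on $Z_A\cap A$ and $f=-1$ on $Z_A\setminus A$, and delete $Z_A$ from $Z$. At the end, put $f=0$ on what remains.

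Then $f$ is odd and $\int|f|\,d\pi\ge3/4$. If $f(x)\neq f(y)$, then one of the chosen sets separates $x$ from $y$, or $-x$ from $-y$. So $\cost(f)\le4\sum_Ac(\partial A)\le g$, contradicting Lemma~\ref{lem:nocheap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Each vertex $x$ of $V$ defines a function $f_x(t)=\sign h(t)$ of a local solution on at most $2S$ variables, and $f_{-x}=-f_x$. Using the distributions $\mu_W$ of Lemma~\ref{lem:csp}, define
$$d(x,y)=\Pr[f_x\ne f_y].$$
Any $\lambda N/(4S)$ vertices depend on at most $\lambda N/2$ variables. On such a set, $d$ is an average of cut pseudometrics and so lies in $\ell_1$. In particular, $d$ is a pseudometric. We have $d(x,-x)=1$, and item~1 of Proposition~\ref{prop:decode} gives $\sum c(x,y)d(x,y)\le1/2$.

Suppose that $d\le d'\le Dd$ for an $\ell_1$ pseudometric $d'$. Decompose $d'$ into cuts and apply Lemma~\ref{lem:demands}:
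$$\frac D2\ge\sum c(x,y)\,d'(x,y)\ge\frac g4\int_Zd'(x,-x)\,d\pi\ge\frac g{16}.$$
So $D\ge g/8$. We may duplicate points and then add a small multiple of the discrete metric. This gives a metric on any number $n\ge|V|$ of points, with the same local property and with distortion at least $g/9$.

It remains to choose the parameters. The modulus $Q=4p_1\cdots p_R$ is at most $\exp(K^{O(1)})$. By Linnik's theorem in the form~\cite[Corollary~18.8]{IK}, every interval $[y,Q^{O(1)}y]$ with $y\ge1$ contains a prime $q\equiv1\pmod Q$. So there is an absolute constant $C$ such that for every $k$ we can arrange
$$k\,e^{K^C}\le N\le k\,e^{2K^C},\qquad |V|\le Ne^{K^C},\qquad \lambda N/(4S)\ge k.$$
Take $K=\lfloor(\frac13\log(n/k))^{1/C}\rfloor$. Then $|V|\le n$ and $D_{n,k,1}\ge K^{1/10000}/9$. If $n/k$ is too small for $K$ to be large, the theorem follows from $D_{n,k,1}\ge1$ by decreasing $c$.
\end{proof}

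\section{Proof of Proposition~\ref{prop:decode}}\label{sec:decode}
We take $h$ to be a normalized sum of $K$ random functions, one for each party. After smoothing, a cheap labeling has a gradient, and the tests force this gradient to be a signed measure of small mass on $\Omega_\sigma$. Two things follow. The gradient correlates with a single $t\in\Omega_\sigma$. And the same measure bounds the effect of removing any one party by about $K^{-1/2}$.

Several ideas here have precedents. The use of an involution with antipodal demands is standard in reductions to Sparsest Cut~\cite{KV}. Real-valued tests with threshold cuts appear in the work of Khot and Moshkovitz~\cite{KMosh}. Passing from a Lipschitz map to a linear one by averaging derivatives goes back to Lindenstrauss~\cite{Lind}. We use no result of~\cite{OAI1,OAI2}, and we claim no priority over those preprints for the general form of the tests.

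\subsection{The graph}
Set
$$\delta=g^{-4},\quad B=Kb,\quad M=B^{12},\quad D=KM+1,\quad\kappa=2^{-10B}D^{-10},\quad\rho_d=\kappa^{d+1},\quad\gamma=\kappa^{2B+4}.$$
A \emph{seed} $\omega$ consists of independent \emph{atoms} $(a_{jl},z_{jl})$, $j\in[K]$, $l\in[M]$, uniform in $\{0,1\}^b\times[-1,1]$. We call the $a_{jl}$ its \emph{frequencies}. For $w\in[0,1]^K$, define
$$\varphi_j(s)=\frac1{\sqrt M}\sum_lz_{jl}\,\chi_{a_{jl}}(s),\qquad h_{\omega,w}(t)=\frac1{\sqrt K}\Bigl(\theta+\sum_jw_j\varphi_j(t_j)\Bigr),$$
where $\theta$ is an independent uniform number in $[-1,1]$.

Obtain $\omega'$ from $\omega$ by resampling each atom with probability $\delta$. Independently, let each $w_j$ be $1$ with probability $1-2\delta$, be $0$ with probability $\delta$, and be uniform in $[0,1]$ otherwise. Write $h'=h_{\omega',w}$, and write $\varphi'_j$ for the functions defined by $\omega'$. Let $w^J$ be $w$ with the coordinates in $J$ set to zero.

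Next we define a small noise. Given a seed, let $u_1,\dots,u_D$ be the constant function $1$ and the functions $t\mapsto\chi_{a_{jl}}(t_j)$. Let $\zeta$ and $\zeta_I$ denote independent sums $\sum_i\eta_iu_i$, where the $\eta_i$ are independent with the standard logistic density $p$. This density is even and satisfies $|p'|\le p$ and $|p''|\le p$. Identify a binary string $I$ of length at most $B$ with the set of $t\in\{0,1\}^B$ that begin with $I$, and put
$$\xi_\varnothing=\rho_0\,\zeta,\qquad\xi_{I0}=\xi_{I1}=\xi_I+\rho_{|I|+1}\,\zeta_I\cdot(\one_{I0}-\one_{I1}).$$
When a noise is added to a function, it is built from the seed of that function. In a pair $(\sigma,h)$, we restrict $h$ to $\Omega_\sigma$.

The weights $c_\sigma$ are the expected weights produced by the following four tests, multiplied by a small absolute constant.
\begin{enumerate}
\item[(T1)] Join $(\sigma,h_{\omega,\one}+\xi_\varnothing)$ and $(\sigma,h'+\xi_\varnothing)$ with weight $\delta^{-1/3}$. The two ends use independent $\theta$ and independent noise.
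\item[(T2)] For each $t\in\Omega_\sigma$, join $(\sigma,h'+\xi_t)$ and $(\sigma,h'+\xi_t+\gamma\one_t)$ with weight $W(t)/(\gamma\log K)$, where $W(t)=1+\max_j|\varphi'_j(t_j)|$.
\item[(T3)] For each $|I|<B$, join $(\sigma,h'+\xi_I)$ and $(\sigma,h'+\xi_{I0})$ with weight $\kappa^{-1/2}/\rho_{|I|}$.
\item[(T4)] For each $|J|\le24$, join $(\sigma,h_{\omega',w^J}+\xi_\varnothing)$ and $(\sigma_{-J},h_{\omega',w^J})$ with weight $\kappa^{-1/2}$.
\end{enumerate}
The measure $\pi$ is the law of the first end in (T1). We symmetrize the weights, which does not change the cost of an odd function.

\begin{proof}[Proof of item 1]
Fix $t\in\Omega_\sigma$ and consider the labeling $\sign h(t)$. By the Berry--Esseen theorem,
\begin{equation}\label{eq:anti}
\Pr\Bigl[\bigl|\textstyle\sum_jw_j\varphi'_j(t_j)\bigr|\le y\Bigr]=O(y/\sqrt K)\qquad(y\ge1).
\end{equation}
Also, conditioned on everything except $\theta$, the value at $t$ of any function in the tests has density at most $\sqrt K/2$.

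In (T1), the values of the two ends at $t$ differ by a random variable with second moment $O(\delta)$. By Chebyshev's inequality and~\eqref{eq:anti}, their signs differ with probability $O(\delta^{1/3})$.

In (T2), only the edge indexed by $t$ can be cut. Conditioned on everything except $\theta$, it is cut with probability at most $\gamma\sqrt K/2$. This requires $|\sum_jw_j\varphi'_j(t_j)|\le2$, or else the negligible event $|\xi_t(t)|\ge1/(2\sqrt K)$. Each $\varphi'_j(t_j)$ is subgaussian, so $\E[W(t)\one_{W(t)>\log K}]\le1/K$. By~\eqref{eq:anti}, the cost of (T2) is $O(1)$.

By the density bound, (T3) and (T4) together cost $O((2^B+K^{25})\sqrt K D\kappa^{1/2})=O(1)$.

It remains to make the graph finite. For each $\sigma$ or $\sigma_{-J}$, the functions in the tests lie in $\exp((Kb)^{O(1)})$ linear spaces of dimension at most $D(B+1)$. Such a space is specified by the frequencies and a string of length $B$. In the sup norm, choose a symmetric $\gamma^2$-net of nowhere zero functions for the balls of radius $2D$ in these spaces. It has $\exp((Kb)^{O(1)})$ elements. Round each function to a nearest net point by an odd measurable map. (The zero function occurs with probability zero.) Rounding changes the sign at $t$ with probability $O(\sqrt K\gamma^2)$, and the total weight is $O(2^BD/\gamma)$. So the cost remains $O(1)$, and it is at most $1$ after scaling.
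\end{proof}

\subsection{The gradient of a cheap labeling}
Let $f$ be a cheap labeling. Composing with the rounding map, we regard $f$ as an odd measurable function on the linear spaces above. Each test contributes $O(g)$ to its cost. For fixed $\sigma$ and frequencies of $\omega'$, put
$$F_I(h)=\E_{\xi}f(\sigma,h+\xi_I),\qquad\mu(t)=\frac{F_t(h'+\gamma\one_t)-F_t(h')}\gamma\quad(t\in\Omega_\sigma).$$
By (T2),
\begin{equation}\label{eq:mass}
\E\sum_tW(t)|\mu(t)|=O(g\log K).
\end{equation}

\begin{lemma}\label{lem:gradient}
We always have $\|\mu\|_1\le\kappa^{-B-2}$. There is a random variable $\err\ge0$ with $\E\err\le\kappa^{1/4}$ such that, for every $v=\sum_ic_iu_i$ with $\|c\|_1\le D$,
$$\Bigl|\partial_vF_\varnothing(h')-\sum_{t\in\Omega_\sigma}\mu(t)v(t)\Bigr|\le\err.$$
\end{lemma}
\begin{proof}
The function $\one_I$ is a combination of $1$ and the functions $\one_{I'0}-\one_{I'1}$ over the proper prefixes $I'$ of $I$, with coefficients of absolute value at most $1$. So adding $v\one_I$ to $\xi_I$ amounts to shifting its logistic coordinates by a vector of $\ell_1$ norm at most $\|c\|_1(B+1)/\rho_{|I|}$. Differentiating the density and using $|p'|\le p$, we get
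$$\bigl|\partial_{v\one_I}(F_{I0}-F_I)(h')\bigr|\le\frac{D(B+1)}{\rho_{|I|}}\,\E_\xi\bigl|f(\sigma,h'+\xi_{I0})-f(\sigma,h'+\xi_I)\bigr|.$$
By (T3), the right sides have total expectation $O(DBg\kappa^{1/2})$.

Since $F_{I0}=F_{I1}$, we have the exact identity
$$\partial_{v\one_I}F_{I0}=\partial_{v\one_{I0}}F_{I0}+\partial_{v\one_{I1}}F_{I1}.$$
Summing over all $|I|<B$ shows that $\partial_vF_\varnothing(h')$ equals $\sum_{t\in\Omega_\sigma}v(t)\,\partial_{\one_t}F_t(h')$, up to the errors above. Strings $t\notin\Omega_\sigma$ contribute nothing, because $\one_t$ vanishes on $\Omega_\sigma$.

Finally, the first and second derivatives of $F_t$ in the direction $\one_t$ are at most $(B+1)/\rho_B$ and $(B+1)^2/\rho_B^2$ in absolute value. The first bound gives the estimate on $\|\mu\|_1$. The second gives $|\partial_{\one_t}F_t(h')-\mu(t)|\le(B+1)^2\kappa^2$, which adds at most $2^BD(B+1)^2\kappa^2$ to the error.
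\end{proof}

\subsection{Decoding}
Write $\E'$ for expectation conditioned on $(\sigma,\omega)$. Define
$$F=\E_\theta F_\varnothing(h'),\qquad \mathcal N=\E'\sum_tW(t)|\mu(t)|.$$
The function $F$ depends on $(\sigma,\omega',w)$. It is smooth in $z'$ and $w$, odd in $z'$, and bounded by $1$. For $j\in[K]$ and $s\in\{0,1\}^b$, put
$$\tilde\varphi_j(s)=\frac1{\sqrt M}\sum_{l:\ (j,l)\text{ resampled}}z'_{jl}\,\chi_{a'_{jl}}(s),\qquad\alpha_{j,s}(\Phi)=\E'[\Phi\,\tilde\varphi_j(s)].$$
The variables $\tilde\varphi_j(s)$ are orthogonal and have second moment $\delta/3$. So Bessel's inequality gives
\begin{equation}\label{eq:bessel}
\sum_{j,s}\alpha_{j,s}(\Phi)^2\le\E'\Phi^2,
\end{equation}
and the same holds conditionally on $w$.

Let $\psi_{jl}(a,z)$ be the $\E'$-expectation of $F$ given that atom $(j,l)$ is resampled to $(a,z)$, minus the average of this expectation over $z$. Let $\mathcal Q=\sum_{j,l}\|\psi_{jl}\|_2^2$, with norms taken in the uniform measure on atoms.

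\begin{lemma}\label{lem:energy}
We have $\E\mathcal Q\ge1/2$ and $\mathcal Q\le1/\delta$. Moreover,
$$\delta\mathcal Q\le \mathcal N\Bigl(\max_{t\in\Omega_\sigma}\frac1{\sqrt K}\sum_j|\alpha_{j,t_j}(F)|+M^{-1/4}\Bigr)+\E'\err+\kappa.$$
\end{lemma}
\begin{proof}
Let $x,x'$ be the two ends in (T1), and let $\bar F=\E'F$. Then
$$\E[f(x)\bar F]=\E[f(x)f(x')]\ge\tfrac34-O(g\delta^{1/3}),$$
so $\E\bar F^2\ge1/2$. The function $\bar F$ is odd in $z$. Its dependence on $z_{jl}$ is through the term $(1-\delta)\psi_{jl}(a_{jl},z_{jl})$, and $\psi_{jl}$ itself does not depend on atom $(j,l)$ of $\omega$. The Efron--Stein inequality in the variables $z_{jl}$ now gives $\E\mathcal Q\ge1/2$.

Let $r_{jl}$ indicate that atom $(j,l)$ is resampled. Under $\E'$, the variables $r_{jl}\psi_{jl}(a'_{jl},z'_{jl})$ are orthogonal. The second moment of each, and its inner product with $F$, both equal $\delta\|\psi_{jl}\|_2^2$. Hence
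$$\delta\mathcal Q=\E'\Bigl[F\sum_{j,l}r_{jl}\,\psi_{jl}(a'_{jl},z'_{jl})\Bigr]\quad\text{and}\quad\delta\mathcal Q\le1.$$

Put $\Psi_{jl}(a,z)=\int_z^1\psi_{jl}(a,y)\,dy$. It vanishes at $z=\pm1$ and satisfies $|\Psi_{jl}|\le2$, $\|\Psi_{jl}\|_2\le2\|\psi_{jl}\|_2$, and $\E_z\Psi_{jl}=\E_z[z\psi_{jl}]$. Integrate by parts in each $z'_{jl}$ and apply Lemma~\ref{lem:gradient}:
$$\delta\mathcal Q\le\E'\sum_t\mu(t)v(t)+\E'\err,\qquad v(t)=\frac1{\sqrt{KM}}\sum_{j,l}w_jr_{jl}\,\Psi_{jl}(a'_{jl},z'_{jl})\,\chi_{a'_{jl}}(t_j).$$

Given $(\sigma,\omega,w)$, the number $v(t)$ is a sum of independent terms, each at most $2/\sqrt{KM}$ in absolute value. Its variance is at most $4/(KM)$, and its mean is $K^{-1/2}\sum_jw_j\alpha_{j,t_j}(F)$. By Bernstein's inequality, all the numbers $v(t)$ are within $M^{-1/4}$ of their means, except with probability $2^Be^{-B^3}$. On the exceptional event we use $|v|\le D$ and $\|\mu\|_1\le\kappa^{-B-2}=e^{O(B^2)}$, so this event contributes at most $\kappa$.
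\end{proof}

\begin{proof}[Proof of item 2]
Let $F^J$ be $F$ evaluated at $w^J$. Let $\hat F^J=\E_\theta f(\sigma_{-J},h_{\omega',w^J})$, which depends on $\sigma$ only through $\sigma_{-J}$. Consider the event
\begin{equation}\label{eq:good}
\mathcal Q\ge\tfrac14,\qquad\mathcal N\le g^7,\qquad\E'\err+\sum_{|J|\le24}\E'|F^J-\hat F^J|\le K^{-3}.
\end{equation}
By Lemma~\ref{lem:energy}, the first condition has probability at least $\delta/4$. By~\eqref{eq:mass}, Lemma~\ref{lem:gradient}, (T4), and Markov's inequality, the other two fail with probability $o(\delta)$. Fix a seed $\omega$ for which~\eqref{eq:good} holds with probability at least $\delta/8\ge K^{-1/300}$ over $\sigma$.

Put $\beta=g^{-12}$ and define
$$L_j(\sigma_{-J})=\bigl\{s:|\alpha_{j,s}(\hat F^J)|\ge\beta/(4\sqrt K)\bigr\}.$$
By~\eqref{eq:bessel}, this list has at most $16K/\beta^2\le K^2$ elements.

Suppose that~\eqref{eq:good} holds. By Lemma~\ref{lem:energy}, some $t\in\Omega_\sigma$ has $\sum_j|\alpha_{j,t_j}(F)|\ge\beta\sqrt K$. Let
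$$H=\bigl\{j:|\alpha_{j,t_j}(F)|\ge\beta/(2\sqrt K)\bigr\}.$$
By~\eqref{eq:bessel} and the Cauchy--Schwarz inequality, $|H|\ge\beta^2K/4\ge K^{1-1/300}$.

We now bound the effect of removing party $i$. The law of $w_i$ dominates $\delta$ times the uniform law on $[0,1]$, and $\partial h'/\partial w_i=\varphi'_i(t_i)/\sqrt K$. Since $|\varphi'_i(t_i)|\le W(t)$, Lemma~\ref{lem:gradient} gives, for \emph{every} $i$,
$$\E'|F-F^{\{i\}}|\le\frac1\delta\,\E'\Bigl|\frac{\partial F}{\partial w_i}\Bigr|\le\frac1\delta\Bigl(\frac{\mathcal N}{\sqrt K}+\E'\err\Bigr)\le\frac{2g^{11}}{\sqrt K}.$$
Define
$$\varepsilon_{ij}=\E_w\Bigl(\E'\bigl[(F-F^{\{i\}})\,\tilde\varphi_j(t_j)\bigm|w\bigr]\Bigr)^2,\qquad T_i=\Bigl\{j:\varepsilon_{ij}>\frac{\delta^{24}\beta^2}{200^2K}\Bigr\}.$$
By~\eqref{eq:bessel}, $\sum_j\varepsilon_{ij}\le4g^{11}/\sqrt K$. So $|T_i|=O(g^{131}\sqrt K)\le K^{0.6}$.

Finally, let $|J|\le24$ and $j\in H\setminus T(J)$. Remove the parties in $J$ one at a time. If $J'$ has been removed and $i$ is next, then
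$$\alpha_{j,t_j}(F^{J'}-F^{J'\cup\{i\}})=\E'\bigl[(F-F^{\{i\}})\,\tilde\varphi_j(t_j)\bigm|w_{i'}=0\text{ for all }i'\in J'\bigr].$$
The conditioning event has probability at least $\delta^{24}$. So the absolute value of this expression is at most $(\delta^{-24}\varepsilon_{ij})^{1/2}\le\beta/(200\sqrt K)$. It follows that $|\alpha_{j,t_j}(F^J)|\ge3\beta/(8\sqrt K)$. By~\eqref{eq:bessel} and~\eqref{eq:good}, replacing $F^J$ by $\hat F^J$ changes this number by at most $\sqrt2K^{-3/2}$. Hence $t_j\in L_j(\sigma_{-J})$.
\end{proof}

\section{Extension to sum-of-squares}
Theorem~\ref{thm:main} used only the consistency of the local distributions. For Theorem~\ref{thm:sos} we replace them by a pseudoexpectation. We use the following special case of the main theorem of Kothari, Mori, O'Donnell, and Witmer.

\begin{theorem}[\cite{KMOW}]\label{thm:KMOW}
Consider a system of constraints of arity $\Delta$ on $n_0$ variables over a finite alphabet. Suppose that each constraint supports an $r$-wise uniform distribution of satisfying assignments, where $2\le r<\Delta$. Let $2\Delta\le k_0\le n_0/2$, and suppose that any $l\le2k_0$ constraints involve at least $(\Delta-r/2)l$ distinct variables. Then there is a pseudoexpectation of degree $\Omega(k_0)$ that satisfies all the constraints.
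\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sos}]
Take one variable in $[m]$ for each edge of $G$. For each $u\in U$, require that the variables on $E(u)$ form one of the words $y_u(\alpha)$. By Lemma~\ref{lem:csp}, item~1, and~\eqref{eq:sparse}, Theorem~\ref{thm:KMOW} applies with $k_0=\lfloor\lambda N/2\rfloor$.

Define the label of $u$ to be the first $\alpha$ whose word appears on $E(u)$. Each $f_x$ becomes a function of at most $2S\Delta$ variables; on assignments that violate a constraint, define it arbitrarily subject to $f_{-x}=-f_x$. We obtain a pseudoexpectation in the variables $f(x)$, $x\in V$, of degree $\Omega(\lambda N/(S\Delta))$. It satisfies $f(-x)=-f(x)$ identically. Increasing $C$ in the proof of Theorem~\ref{thm:main} if necessary, we may assume that the degree is at least $k$. For each $\sigma$, the pseudoexpectation induces a probability distribution on $\Omega_\sigma$. So $\tilde\E\cost(f)\le1$.

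For Sparsest Cut, use capacities $c$, and put demand $\pi(x)$ between $x$ and $-x$ for each $x\in Z$, with $Z$ from Lemma~\ref{lem:demands}. Every cut has sparsity at least $g/4$. The pseudoexpectation separates all the demand, which is at least $1/4$, and cuts capacity at most $1/2$. So the gap is at least $g/8$.

For Min UnCut, replace each edge $\{x,y\}$ by an edge $\{x,-y\}$ of the same weight, and add all the edges $\{x,-x\}$ with weight $g$. The pseudoexpectation leaves weight at most $1/2$ uncut. A cut that leaves weight at most $g/2$ uncut would be odd, and would be a cheap labeling. By Lemma~\ref{lem:nocheap}, the gap is at least $g$. Deleting loops lowers both values by the same amount, so it does not decrease the gap. In both cases, we add isolated vertices to reach $n$ vertices.
\end{proof}

\section{Open problems}
We end with three questions that our construction does not answer.

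\begin{question}
What is the correct exponent in Theorem~\ref{thm:main}? Is $D_{n,\sqrt n,1}=(\log n)^{1/2+o(1)}$?
\end{question}

\begin{question}
Is $D_{n,\sqrt n,p}$ bounded for a fixed $p\in(1,2)$? Our test (T2) bounds the $\ell_1$ norm of the gradient, and we do not know a substitute for it when $p>1$.
\end{question}

\begin{question}
Does Theorem~\ref{thm:sos} hold for Uniform Sparsest Cut? Our proof says nothing about cuts that are invariant under $x\mapsto-x$.
\end{question}

\end{document}
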